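\documentclass[11pt]{article}
\usepackage{amsthm,amssymb,amsmath}
\usepackage{stmaryrd}
\usepackage{hyperref,url}
\usepackage[boxed,noend]{algorithm2e}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Open question}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\CC}{\mathbb C}
\newcommand{\KK}{\mathbb K}
\newcommand{\MM}{\mathbb M}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Fb}{\overline{\mathbb F}_p}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
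\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cY}{\mathcal Y}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\dlog}{dlog}

\begin{document}

\title{A classification of Lucas congruences\\ for diagonals of rational functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the primes $p$ for which the coefficients of a diagonal of a rational function, in any number of variables, satisfy Lucas congruences modulo $p$.
Either there are finitely many such primes or, with finitely many exceptions, they are the primes that split completely in the field generated by the traces of the monodromy.
The second case occurs precisely when the diagonal spans the Hodge line of an irreducible variation of Hodge structure of Calabi--Yau type and its local exponents satisfy explicit inequalities.
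The proof is effective.
It gives an algorithm that settles the Lucas congruences simultaneously for all primes not dividing the constant term of the denominator.
\end{abstract}

\section{Introduction}

\subsection{Overview}

Let $x=(x_1,\dots,x_m)$, and let $q=p^h$ be a power of a prime, with $h \geq 1$.
A series $f=\sum_n a_nx^n\in\Q\llbracket x\rrbracket$ with $a_0=1$ is \emph{$q$-Lucas} if its coefficients are $p$-integral and
\[
	a_{qn+r}\equiv a_n\,a_r \mod p
	\qquad\text{for all $n\in\Z_{\geq0}^m$ and $r\in\{0,\dots,q-1\}^m$.}
\]
For $q=p$ this says that $a_n \bmod p$ is a product over the base-$p$ digits of $n$, and we then call $p$ a \emph{Lucas prime} of $f$.
Every prime is a Lucas prime for the binomial coefficients, by Lucas' theorem, and for the Ap\'ery numbers, by a theorem of Gessel~\cite{Gessel}.
Both generating functions are diagonals of rational functions, in the sense recalled in Section~\ref{Notation}.

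Rowland and Yassawi~\cite{RY}, building on work of Denef and Lipshitz~\cite{DL}, showed how to compute a finite automaton for a diagonal modulo a given prime power.
Congruences to one fixed modulus can then be proved by machine.
A statement about all primes involves infinitely many automata, and for such statements they gave a sufficient condition for Lucas congruences~\cite[Theorem~5.2]{RY}.

Many other sufficient conditions are known.
They apply to binomial sums~\cite{McIntosh,Malik--Straub}, constant terms of powers of Laurent polynomials~\cite{SvS,Mellit--Vlasenko,Henningsen--Straub}, hypergeometric series~\cite{ABD}, and expansions of modular forms~\cite{BTY}.
Vargas-Montoya~\cite{VM} obtained weaker relations of the same shape from Frobenius structures and maximal unipotent monodromy, and Straub~\cite{Straub} obtained congruences for a restricted set of digits.
One reason for the interest is that Lucas congruences for infinitely many primes lead to algebraic independence~\cite{AB,ABD}.

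Conditions that are also necessary have been available only for special classes.
Allouche, Gouyou-Beauchamps, and Skordev~\cite{AGS} proved that an algebraic series in one variable is $p$-Lucas for all large $p$ if and only if it is $J(x)^{-1/2}$ for a polynomial $J$ of degree at most $2$ with $J(0)=1$; see also~\cite{ABD}.
Delaygue~\cite{Delaygue} gave an effective criterion for factorial ratios.

Here we treat all diagonals.
The answer involves three invariants that live in characteristic $0$.
Let $M$ be the $\Qb(x)$-span of a diagonal $f$ and its partial derivatives of all orders.
It is finite-dimensional~\cite{Lipshitz}, and the branches of the analytic continuation of $f$ span a finite-dimensional monodromy representation.
\begin{itemize}
\item
The \emph{trace field} $E$ of $f$ is the field generated over $\Q$ by the traces of this representation.
\item
Let $Z$ be an irreducible hypersurface, with local equation $v=0$ at a general point.
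The \emph{least exponent} $\lambda_Z(f)$ is the largest $\lambda$ such that, in sectors near that point, every branch of $f$ is $O(|v|^\lambda\,|\log v|^j)$ for some $j$.
For $m=1$ it is the smallest local exponent of the minimal differential equation of $f$ at the point $Z$.
\item
If $M$ is irreducible as a differential module (by which we always mean irreducible over $\CC(x)$), then it underlies a polarizable complex variation of Hodge structure, unique up to renumbering; see Section~\ref{periods}.
We say $f$ is \emph{of Calabi--Yau type} if $M$ is irreducible and the last nonzero step of its Hodge filtration is the line spanned by $f$.
\end{itemize}

\begin{theorem}\label{main}
Let $f\in\Q\llbracket x_1,\dots,x_m\rrbracket$ be a diagonal of a rational function, with $f(0)=1$.
Consider the following conditions.
\begin{enumerate}
\item[\rm(i)]
$f$ is of Calabi--Yau type.
\item[\rm(ii)]
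$\lambda_Z(f)\leq0$ for every irreducible hypersurface $Z\subset\CC^m$, and $\lambda_Z(f)\leq1$ for each of the hypersurfaces $Z=\{x_i=\infty\}$ of $(\mathbb P^1)^m$.
\end{enumerate}
If one of them fails, then only finitely many primes have a power $q$ for which $f$ is $q$-Lucas.

If both hold, then $E$ is a finite Galois extension of $\Q$, and for all but finitely many primes $p$ and all $h\geq1$ the series $f$ is $p^h$-Lucas if and only if the residue degree of $p$ in $E$ divides $h$.
In particular, up to a finite set, the Lucas primes of $f$ are the primes that split completely in $E$.
\end{theorem}

No assumption is made on the singularities of the rational function, on its Newton polytope, or on the differential equations of $f$.
The finite sets in the theorem can be bounded, and this allows a machine to handle all primes at once.

\begin{theorem}\label{algorithm theorem}
There is an algorithm which takes a diagonal $f$ of $R/Q$, where $R$ and $Q$ are integer polynomials, $Q(0)\neq0$, and $f(0)=1$, and decides whether $f$ has infinitely many Lucas primes.
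If not, it lists the Lucas primes $p\nmid Q(0)$.
If so, it computes $E$ and lists the primes $p\nmid Q(0)$ at which being a Lucas prime differs from splitting completely in $E$.
In particular, if $Q(0)=\pm1$, then it is decidable whether $f$ is $p$-Lucas for every prime $p$.
\end{theorem}

We follow Deligne~\cite{Deligne84} and Christol~\cite{Christol} in regarding a diagonal as an integral over a vanishing cycle.
Its relation to the Cartier operator on differential forms also goes back to~\cite{Deligne84}; for related uses of that operator see Katz~\cite{Katz} and Beukers and Vlasenko~\cite{BV}.
The difficulty is that $M$ is only a subquotient of the cohomology of an open variety, and there is no evident reason for it to be compatible with Frobenius.

In Section~\ref{periods} we show that $M$ always contains an irreducible module consisting of integrals over a linear combination of vanishing tori in a smooth \emph{projective} family.
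In Section~\ref{kernel} we reduce modulo $p$.
There the Cartier operator acts by conjugating the coefficients of this linear combination, and the $p$-kernel of $f$ turns out to contain the conjugate Hodge bundles, up to a simple pole at infinity.
Theorem~\ref{main} is deduced in Section~\ref{Lucas} and Theorem~\ref{algorithm theorem} in Section~\ref{computing}.
Section~\ref{examples} contains consequences and examples.

\subsection{Diagonals and the Cartier operator}\label{Notation}

Let $B=\{b_1,\dots,b_m\}$ be a set partition of $\{1,\dots,k\}$, and put $x_i=\prod_{j\in b_i}z_j$.
As in~\cite[Section~5]{RY}, the operator $\mathcal D_B$ keeps those terms of a power series in $z_1,\dots,z_k$ that are monomials in $x_1,\dots,x_m$.
A \emph{diagonal} is a series
\[
	f=\mathcal D_B(R/Q),\qquad R,Q\in\Z[z_1,\dots,z_k],\quad Q(0)\neq0.
\]
This class contains the algebraic power series over $\Q$ and their images under the operators $\mathcal D_B$~\cite[Theorem~6.2]{DL}.
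From now on $f$ is a diagonal with $f(0)=1$.

In a field of characteristic $p$ with $p$-basis $x_1,\dots,x_m$, every element has a unique expansion
\[
	g=\sum_{r\in\{0,\dots,p-1\}^m}x^r\,\Lambda_r(g)^p .
\]
This defines the \emph{Cartier operators} $\Lambda_r$, which are additive and satisfy $\Lambda_r(g_1g_2^p)=\Lambda_r(g_1)\,g_2$.
Applying $h$ of them to $f \bmod p$ produces the series
\begin{equation}\label{level}
	\sum_n (a_{p^hn+r}\bmod p)\,x^n,\qquad r\in\{0,\dots,p^h-1\}^m,
\end{equation}
which form \emph{level $h$ of the $p$-kernel}.
If $f$ is $p^h$-Lucas, they are all constant multiples of $f \bmod p$.
Comparing coefficients shows that $f$ is $q$-Lucas if and only if $f^{1-q}\bmod p$ is a polynomial of degree at most $q-1$ in each variable.

\section{Diagonals as integrals over vanishing tori}\label{periods}

\subsection{Semistable families}\label{semistable}

Varieties in this section are defined over $\Qb\subset\CC$ or over $\Qb(x)$.
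Let $X$ be the blow-up of $(\mathbb P^1)^m$ at the origin, let $X_0$ be the exceptional divisor, and let $X_\infty=\sum_i\{x_i=\infty\}$.
For $m=1$ we have $X=\mathbb P^1$ and $X_0=\{0\}$.

Let $Y$ be a smooth projective variety of pure dimension $w$ over $\Qb(x)$, not necessarily connected.
Let $H=H^w_{\mathrm{dR}}(Y)$, with its Gauss--Manin connection, and let $F=H^0(Y,\Omega^w)\subseteq H$.
Semistable reduction in codimension one (\cite{KKMS}, \cite[Section~6]{Viehweg}) provides
\begin{itemize}
\item
a smooth irreducible variety $S$, with function field $K$, and a quasi-finite morphism $\pi:S\to X$ whose image contains the generic point of every prime divisor;
\item
a projective morphism $\varphi:\cY\to S$, with generic fiber $Y\otimes K$, that is semistable along a smooth divisor $S_\partial\supseteq\pi^{-1}(X_0)$.
\end{itemize}
Semistability means that $\varphi$ is smooth outside $S_\partial$ and is given over $S_\partial$, in \'etale coordinates, by
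\[
	(u_0,\dots,u_w,y_2,\dots,y_m)\mapsto(u_0\cdots u_j,\;y_2,\dots,y_m)
\]
for some $j\leq w$, where the first coordinate on $S$ is an equation of $S_\partial$.
Write $\Omega^\bullet$ for the relative de Rham complex with logarithmic poles along $\varphi^{-1}(S_\partial)$, and put
\[
	\cH=R^w\varphi_*\Omega^\bullet,\qquad \cF=\varphi_*\Omega^w .
\]

Choose a general direction $c=(1,c_2,\dots,c_m)\in\Qb^m$ and a point $o\in S$ above the corresponding point of $X_0$.
If $e$ is the ramification index at $o$, then
\[
	x_1=t^e,\qquad x_i=t^e(c_i+y_i)\quad(2\leq i\leq m)
\]
defines \'etale coordinates $t,y$ at $o$.
In this way both $K$ and $\Qb\llbracket x\rrbracket$ are embedded in the fraction field $\KK$ of $\Qb\llbracket t,y\rrbracket$.

A \emph{corner} is a point $P\in\varphi^{-1}(o)$ with local coordinates $u,y$ in which $t=u_0\cdots u_w$.
Near a corner, a section $\eta$ of $\cH$ is represented by a form $\xi\dlog u$, where $\xi\in\Qb\llbracket u,y\rrbracket$ and $\dlog u=\frac{du_1}{u_1}\wedge\dots\wedge\frac{du_w}{u_w}$.
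Define
\begin{equation}\label{corner}
	\gamma_P(\eta)=\sum_{n\geq0}\bigl(\text{coefficient of $(u_0\cdots u_w)^n$ in $\xi$}\bigr)\,t^n\in\Qb\llbracket t,y\rrbracket .
\end{equation}
This is well defined, since an exact form has $\xi=\sum_i(u_i\partial_{u_i}-u_0\partial_{u_0})\xi_i$.
It extends to a $K$-linear map $\gamma_P:H\otimes K\to\KK$.

Analytically, $(2\pi i)^w\gamma_P$ is integration over the vanishing torus $|u_1|=\dots=|u_w|=\varepsilon$.
We therefore also regard $\gamma_P$ as an element of $V=H_w(Y_x(\CC),\Q)$, where $x$ ranges over the image of a small sector at $o$.
The fundamental group of a dense open subset of $X$ acts on $V$.
Let $N$ be the logarithm of the unipotent part of the monodromy around $X_0$, and let
\[
	\Gamma=\sum_P\Q\,\gamma_P\subseteq V .
\]
Write $H_\CC=H\otimes\CC(x)$.
Every $\gamma\in V_\CC$ defines, by integration, a map from $H_\CC$ to functions on the sector, and this map commutes with derivations.
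Let $V_\gamma\subseteq V_\CC$ be the subrepresentation generated by $\gamma$.

We use the following standard facts.
\begin{enumerate}
\item[(H1)]
Gauss--Manin connections are regular, so their submodules and morphisms over $\CC(x)$ correspond to those of the associated local systems~\cite{Deligne70}.
Thus $\gamma(H_\CC)$ is the quotient of $H_\CC$ dual to $V_\gamma$, and $(\epsilon\gamma)(H_\CC)\subseteq\gamma(H_\CC)$ for every endomorphism $\epsilon$ of the representation $V_\CC$.
\item[(H2)]
The sheaves $R^j\varphi_*\Omega^i$ are locally free, and the Hodge--de Rham spectral sequence degenerates.
The bundle $\cH$ is the canonical extension, whose sections are the classes with periods of at most logarithmic growth, and $\cF$ is a subbundle (\cite{Steenbrink}, \cite[Chapter~11]{PS}).
\item[(H3)]
We have $\Gamma=N^wV$, and for each nonzero $\gamma\in\Gamma_\CC$ there is a section $\omega$ of $\cF$ near $o$ such that $\gamma(\omega)$ does not vanish at $o$.
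Indeed, the constant terms of the series \eqref{corner} are the Poincar\'e residues at the corners.
In Steenbrink's description of the limit mixed Hodge structure~\cite[Chapter~11]{PS}, their common kernel is the weight space $W_{2w-1}=\ker N^w$, and the quotient by this space is of type $(w,w)$.
\item[(H4)]
The representation $V$ is semisimple.
Each irreducible constituent $\MM_i$ of $V_\CC^*$ underlies a polarizable complex variation of Hodge structure, unique up to renumbering, and $V_\CC^*=\bigoplus_i\MM_i\otimes I_i$ as variations, with constant complex Hodge structures $I_i$ (\cite{Deligne71}, \cite[Proposition~1.13]{Deligne87}).
\end{enumerate}
Since $\KK$ and $\CC(x)$ are linearly disjoint over $\Qb(x)$, an inclusion between $\Qb(x)$-subspaces of $\KK$ can be checked after extending scalars to $\CC(x)$.

\begin{lemma}\label{Hodge line}
Let $\gamma\in\Gamma\otimes\Qb$ be nonzero, and suppose that $V_\gamma$ is irreducible.
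\begin{enumerate}
\item[\rm(a)]
The differential module $\gamma(H)$ is irreducible, and $\gamma(F)$ is the last nonzero step of its Hodge filtration.
\item[\rm(b)]
Suppose that $\gamma(F)=\Qb(x)f$, and let $\Delta=\sum_Z\lambda_Z(f)\,Z$, summed over the prime divisors of $X$.
Then
\[
	\gamma(\cF)=\cO_S(\pi^*\Delta)\,f\qquad\text{and}\qquad N^wV_\gamma=\CC\gamma .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By (H1) and (H4), the map $H_\CC\to\gamma(H_\CC)$ is the projection to one summand $\MM_i\otimes I_i$ followed by a linear form on $I_i$.
Since $F$ is the step $F^w$ of the Hodge filtration and $F^{w+1}=0$, the part of $F$ in this summand is either zero or the tensor product of the last nonzero steps of $\MM_i$ and $I_i$.
Hence $\gamma(F)$ is either zero or the last nonzero step of $\MM_i$.
It is not zero, by (H3).

(b) The decomposition in (H4) extends to the canonical extensions and to their Hodge subbundles.
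Therefore the image of $\cF$ in $K\otimes\gamma(H)$ consists of all the elements of $K\otimes f$ that lie in the canonical extension.
The periods of $a\otimes f$ are $a$ times the linear combinations of branches of $f$.
They have at most logarithmic growth exactly where $\operatorname{div}a+\pi^*\Delta\geq0$.
This proves the first equality.

In particular, the image of $\cF$ in $K\otimes\gamma(H)$ is generated near $o$ by the image of one section $\omega$.
Each $\gamma'\in V_\gamma$ factors through $\gamma(H_\CC)$, so $\gamma'(\cF)$ is generated near $o$ by $\gamma'(\omega)$.
By (H3), the linear form $\gamma'\mapsto\gamma'(\omega)(o)$ is injective on $\Gamma_\CC\cap V_\gamma$.
This space contains $\gamma$, and it equals $N^wV_\gamma$ because $V_\gamma$ is a direct summand of $V_\CC$.
\end{proof}

\subsection{Passing to a projective family}

The next proposition is where we use the fact that $f$ is a diagonal.
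Its proof relies on admissible variations of rational mixed Hodge structure~\cite{SZ,Kashiwara}; see also~\cite[Chapter~14]{PS}.
These form an abelian tensor category, and their weight-graded pieces are semisimple local systems.
The global flat sections of such a variation form a constant subvariation; this is the theorem of the fixed part.
Taking the limit along a germ of a curve is an exact tensor functor to mixed Hodge structures, and the weight filtration $W^{\lim}$ of the limit is the monodromy filtration of $N$ relative to $W$.

\begin{proposition}\label{projective}
There exist $Y$, $\cY$, and $o$ as in Section~\ref{semistable}, and a nonzero $\gamma\in\Gamma\otimes\Qb$, such that $V_\gamma$ is irreducible and $\gamma(H)\subseteq M$.
\end{proposition}

\begin{proof}
Let $d=k-m$.
For $x\in(\CC^*)^m$, the equations $\prod_{j\in b_i}z_j=x_i$ define a variety $\mathbb T_x\cong(\CC^*)^d$.
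Let $U_x\subseteq\mathbb T_x$ be the complement of $Q=0$.
Choose a smooth projective compactification of the generic $U_x$ with simple normal crossing boundary.
For $0\leq w\leq d$, let $Y^w$ be the disjoint union of the $(d-w)$-fold intersections of boundary components.
Over a dense open subset of $X$, the groups $H^d(U_x,\Q)$ form an admissible variation $\cU$.
Its weights lie between $d$ and $2d$, and the local system $\Gr^W_{2d-w}\cU$ is a subquotient of $H^w(Y^w_x,\Q)$~\cite{Deligne71}.
Choose semistable families for all the $Y^w$, and choose a direction $c$ that is general for all of them.
Limits are taken along $x=sc$ as $s\to0$.

\emph{Step 1.}
For small $x$, the compact torus in $\mathbb T_x$ defined by $|z_j|=|x_i|^{1/|b_i|}$ for $j\in b_i$ lies in $U_x$.
Let $\theta$ be integration over this torus, divided by $(2\pi i)^d$.
By Cauchy's formula, $f$ is the value of $\theta$ on $R/Q$ times the invariant volume form of $\mathbb T_x$.

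We claim that $\theta:\cU_{\lim}\to\Q(-d)$ is a morphism of mixed Hodge structures.
The Milnor fiber of the function $s$ at $z=0$ is $\Phi=\{z\in\mathbb T_x:|z_j|<\varepsilon\text{ for all }j\}$.
It retracts onto the compact torus, and it lies in $U_x$ because $Q(0)\neq0$.
The restriction maps
\[
	\Q(-d)=H^d(\mathbb T_x,\Q)_{\lim}\longrightarrow\cU_{\lim}\longrightarrow H^d(\Phi,\Q)
\]
are morphisms of mixed Hodge structures, by the functoriality of nearby cycles for mixed Hodge modules~\cite{Saito}.
Their composite is an isomorphism, and it identifies the second map with $\theta$.

\emph{Step 2.}
Let $\cU'$ be the quotient of $\cU$ by the largest subvariation on which $\theta$ vanishes.
We claim that $\theta$ vanishes on no nonzero local subsystem of $\cU'_\CC$.

Let $\cG=\Gr^W\cU'$, and let $A$ be the space of morphisms of local systems $\cG\to\cU'$.
By the theorem of the fixed part, $A$ is a mixed Hodge structure and $A\otimes\cG\to\cU'$ is a morphism of variations.
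By Step~1, composition with $\theta$ is a morphism of mixed Hodge structures $A\to\Hom(\cG_{\lim},\Q(-d))$.
Let $A_0$ be its kernel.
The image of $A_0\otimes\cG$ is a subvariation of $\cU'$ on which $\theta$ vanishes, so $A_0=0$.
Since $\cG_\CC$ is semisimple and has the same constituents as $\cU'_\CC$, every irreducible local subsystem of $\cU'_\CC$ is the image of an element of $A\otimes\CC$.
The claim follows.

\emph{Step 3.}
By Step~2 and regularity, $\theta$ maps the differential module of $\cU'$ isomorphically onto a module of functions, which contains $M_\CC=\CC(x)M$.
An irreducible submodule of $M_\CC$ therefore corresponds to an irreducible local subsystem $\MM\subseteq\cU'_\CC$.
Let $w$ be maximal such that $\MM\subseteq W_{2d-w}\,\cU'_\CC$, and let $Y=Y^w$.
Then $\MM$ embeds in $\Gr^W_{2d-w}\cU'_\CC$, so by semisimplicity there is a surjection of local systems $V_\CC^*\to\MM$.
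Composing it with $\theta$ gives a nonzero $\gamma_0\in V_\CC$ such that $\gamma_0(H_\CC)\subseteq M_\CC$.

If $i\leq2d-w$ and $j\geq2d$, then $j-i\geq w$.
By the definition of the relative monodromy filtration, the map
\[
	N^w:\Gr^{W^{\lim}}_j\Gr^W_i\cU'\longrightarrow\Gr^{W^{\lim}}_{j-2w}\Gr^W_i\cU'
\]
is then injective.
Hence
\[
	\ker N^w\cap W_{2d-w}\subseteq W^{\lim}_{2d-1}\subseteq\ker\theta ,
\]
where the last inclusion comes from Step~1.
So $\gamma_0$ vanishes on the kernel of $N^w$ in $V_\CC^*$.
That is, $\gamma_0\in N^wV_\CC=\Gamma_\CC$.

\emph{Step 4.}
We have shown that $\Gamma'=\{\gamma\in\Gamma_\CC:\gamma(H)\subseteq M_\CC\}$ is nonzero.
The series $f$ and $\gamma_P(\eta)$, for $\eta\in H$, lie in $\KK$.
Hence $\Gamma'$ is stable under $\operatorname{Aut}(\CC/\Qb)$, and it contains a nonzero element of $\Gamma\otimes\Qb$.
By (H1) and (H3), $\Gamma'$ is also stable under the endomorphisms of the representation $V_\CC$.
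Decompose $V\otimes\Qb$ into irreducible representations, and let $\gamma$ be a nonzero component of that element.
\end{proof}

\section{The $p$-kernel for large primes}\label{kernel}

\subsection{Models}\label{models}

We first isolate the finite amount of algebraic data on which the rest of the argument depends.
Let $\gamma=\sum_Pc_P\gamma_P$, where the $c_P$ lie in a Galois number field $L$.
For $\tau\in\Gal(L/\Q)$, put $\tau\gamma=\sum_P\tau(c_P)\gamma_P$ and
\[
	M_\tau=(\tau\gamma)(H),\quad F_\tau=(\tau\gamma)(F),\quad
	\cH_\tau=(\tau\gamma)(\cH),\quad \cF_\tau=(\tau\gamma)(\cF).
\]
Note that $\tau$ acts only on the numbers $c_P$.
Define
\[
	T=\bigl\{\tau\in\Gal(L/\Q)\,:\,F_\tau=\Qb(x)f\ \text{ and }\ \cF_\tau\subseteq\cO_S(\pi^*X_\infty)\,f\bigr\}.
\]

\begin{definition}\label{model}
A \emph{model} for $f$ consists of $Y$, $S$, $\cY$, $o$, the corners, and \'etale coordinates as in Section~\ref{semistable}, together with $L$, the numbers $c_P$, and the following bases.
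We cover $S$ by finitely many affine \emph{charts}, on each of which $\pi^*X_\infty$ has an equation $\rho$.
On each chart, and for all $i,j$, we fix \v{C}ech cocycles for the complex $\Omega^{\geq i}$ whose leading terms form a basis of $R^j\varphi_*\Omega^i$.
We do the same for $Y$ over $\Qb(x)$.
We require three conditions.
\begin{enumerate}
\item[(C1)] $M_1\subseteq M$.
\item[(C2)] Each $F_\tau$ is nonzero and generates $M_\tau$ as a differential module.
\item[(C3)] If $\tau\in T$, then $F_\tau=F_1$ and $\cF_\tau=\cF_1$.
\end{enumerate}
The images of the chosen bases under $\tau\gamma$ are the \emph{generators} of $M_\tau$, $F_\tau$, $\cH_\tau$, and $\cF_\tau$.
\end{definition}

We will see in Section~\ref{Lucas} that Proposition~\ref{projective} provides a model.
For now, fix any model.
Its data are given by finitely many polynomials over $\Qb$, so for large $p$ they can be reduced modulo each place $\mathfrak p$ of $\Qb$ above $p$.
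Call $p$ \emph{good} if $p\nmid e\,Q(0)$, $p$ is unramified in $L$, and for each $\mathfrak p$ the reduced data exist and keep their geometric properties.
That is, $Y$ remains smooth, $S$, $\pi$, and $\varphi$ remain as in Section~\ref{semistable}, coordinates remain coordinates, and the cocycles still give bases.
By spreading out, all but finitely many primes are good.

In the proofs we remove finitely many further primes from the good ones, always independently of $h$ and always in order to ensure one of the following.
\begin{enumerate}
\item[(G1)] A given identity with coefficients in $K$ or $\Qb(x)$, or in the coordinate ring of a chart, can be reduced.
\item[(G2)] A given finite list of linearly independent series remains independent.
\item[(G3)] A given element of $K$ that is not regular on a chart remains so.
\item[(G4)] The prime exceeds a given number.
\end{enumerate}

Fix a place $\mathfrak p$ above a good prime.
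Let $\sigma\in\Gal(L/\Q)$ be the inverse of the Frobenius element at $\mathfrak p$, so that $\sigma(a)^p\equiv a \bmod\mathfrak p$ for integral $a$.
Expansion in \'etale coordinates commutes with reduction, and hence so does formula~\eqref{corner}.
Thus the generators reduce to elements of the fraction field $\KK_p$ of $\Fb\llbracket t,y\rrbracket$.
This field contains $\Fb\llbracket x\rrbracket$ and the function field of the reduction of $S$.
Since $p\nmid e$, the Jacobian of $x$ with respect to $t,y$ is nonzero.
So $x$ is a $p$-basis both of $\KK_p$ and of that function field.

\subsection{Hodge bundles in the $p$-kernel}

In this subsection, $\cO\subset\KK_p$ is a ring of one of two kinds.
\begin{itemize}
\item
$\cO$ is the local ring of a prime divisor on the reduction of $S$.
Then $\varpi$ is a uniformizer, $\rho$ is the equation of $\pi^*X_\infty$ on a chart meeting the divisor, and $\cH_\tau(\cO)$ and $\cF_\tau(\cO)$ are the $\cO$-spans of the reduced generators of $\cH_\tau$ and $\cF_\tau$ on that chart.
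\item
$\cO=\Fb(x)$.
Then $\varpi=\rho=1$, and $\cH_\tau(\cO)$ and $\cF_\tau(\cO)$ are the spans of the reduced generators of $M_\tau$ and $F_\tau$.
\end{itemize}
In both cases $\cF_\tau(\cO)\subseteq\cH_\tau(\cO)$.
For an $\cO$-module $\cN\subset\KK_p$, let $\cN^{[p]}$ be the $\cO$-span of the $p$th powers of its elements.

\begin{proposition}\label{Cartier}
For each $\tau$ we have $\cH_\tau(\cO)=\cF_{\sigma\tau}(\cO)^{[p]}$.
\end{proposition}

\begin{proof}
Let $\cY_\cO$ be the reduced family over $\cO$; for $\cO=\Fb(x)$ this is the reduction of $Y$.
The Cartier isomorphism holds for semistable morphisms~\cite[Theorem~4.12]{Kato}.
It gives the conjugate spectral sequence
\[
	E_2^{j,i}=\cO\otimes_{\mathrm{Frob},\,\cO}H^j(\cY_\cO,\Omega^i)\ \Longrightarrow\ H^{i+j}(\cY_\cO,\Omega^\bullet).
\]
The modules $H^j(\cY_\cO,\Omega^i)$ have bases that lift to de Rham cocycles, so the Hodge--de Rham spectral sequence degenerates.
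Hence the terms $E_2^{j,i}$ are free, and their total rank is that of the abutment.
It follows, page by page, that all the differentials vanish (compare~\cite[Section~2]{Katz}).
So the edge map $H^w(\cY_\cO,\Omega^\bullet)\to E_2^{0,w}$ is surjective.
If $(\omega_j)$ is the chosen basis of $H^0(\cY_\cO,\Omega^w)$, we can write this map as $\eta\mapsto\sum_jA_j(\eta)\otimes\omega_j$, and every tuple in $\cO$ occurs as $(A_j(\eta))_j$.

Near a corner $P$, write $\omega_j=\xi_j\dlog u$.
By the definition of the Cartier isomorphism, $\eta$ is represented there by $\sum_jA_j(\eta)\,\xi_j^p\dlog u$, up to an exact form.
Extracting coefficients as in \eqref{corner} commutes with $p$th powers, so
\[
	\gamma_P(\eta)=\sum_jA_j(\eta)\,\gamma_P(\omega_j)^p .
\]
Multiply by $\tau(c_P)\equiv\sigma\tau(c_P)^p$ and sum over $P$.
This gives
\[
	(\tau\gamma)(\eta)=\sum_jA_j(\eta)\,\bigl((\sigma\tau\gamma)(\omega_j)\bigr)^p ,
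\]
and the proposition follows on letting $\eta$ vary.
\end{proof}

Let $\cK_h(\cO)$ be the $\cO$-span of level $h$ of the $p$-kernel, that is, of the series \eqref{level}.

\begin{theorem}\label{lower bound}
For all $h\geq1$ we have $\cF_{\sigma^h}(\cO)\subseteq\rho^{-1}\cK_h(\cO)$.
\end{theorem}

\begin{proof}
We first show that, for a finitely generated $\cO$-module $\cN\subset\KK_p$ and $g\in\KK_p$,
\begin{equation}\label{roots}
	g^p\in\varpi^{1-p}\cN^{[p]}\quad\Longrightarrow\quad g\in\cN .
\end{equation}
Let $(n_i)$ be a basis of $\cN$, and write $g^p=\sum_i\alpha_in_i^p$ with $\alpha_i\in\varpi^{1-p}\cO$.
The Cartier operators preserve the fraction field of $\cO$.
Applying $\Lambda_r$ with $r\neq0$ gives $\sum_i\Lambda_r(\alpha_i)n_i=0$, so $\Lambda_r(\alpha_i)=0$.
Thus $\alpha_i=\Lambda_0(\alpha_i)^p$.
A $p$th power cannot have a pole of order between $1$ and $p-1$, so $\Lambda_0(\alpha_i)\in\cO$, and $g=\sum_i\Lambda_0(\alpha_i)n_i\in\cN$.

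By (C2), each generator of $\cH_\tau$ on a chart is a sum of terms $D(g)$, where $g$ is a generator of $\cF_\tau$ and $D$ is a polynomial in the $\partial/\partial x_i$ with coefficients in $K$.
By (C1), each generator of $\cH_1$ also has the form $D(f)$.
The same holds for $M_\tau$ and $F_\tau$, with coefficients in $\Qb(x)$.
Fix these finitely many identities; by (G1) they hold modulo $\mathfrak p$.
For each operator $D$ on a chart there is a nonzero regular function $a$ such that $a\,D\circ\rho^{-1}$ is a polynomial in regular vector fields with regular coefficients.
By B\'ezout's theorem, the multiplicities of the zeros of $a \bmod \mathfrak p$ are bounded independently of $\mathfrak p$.
So by (G1) and (G4) we may assume that
\begin{equation}\label{poles}
	D(\rho^{-1}\cO)\subseteq\varpi^{1-p}\cO
\end{equation}
for each $D$ and every corresponding $\cO$.

We now use induction.
Let $h\geq0$.
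Let $g=f$ if $h=0$, and let $g$ be a generator of $\cF_{\sigma^h}(\cO)$ if $h\geq1$.
Then $g\in\rho^{-1}\cK_h(\cO)$, trivially or by the induction hypothesis.
Each series in level $h$ of the $p$-kernel has the form $\sum_rx^rn_r^p$ with the $n_r$ in level $h+1$, and $x^r\rho^p\in\cO$ for $r\in\{0,\dots,p-1\}^m$.
Hence
\[
	g=\sum_i\alpha_i\,(n_i/\rho)^p\qquad\text{with $\alpha_i\in\rho^{-1}\cO$ and $n_i\in\cK_{h+1}(\cO)$.}
\]
Derivations kill $p$th powers, so $D(g)=\sum_iD(\alpha_i)(n_i/\rho)^p$.
By Proposition~\ref{Cartier} and \eqref{poles},
\[
	\cF_{\sigma^{h+1}}(\cO)^{[p]}=\cH_{\sigma^h}(\cO)\subseteq\varpi^{1-p}\bigl(\rho^{-1}\cK_{h+1}(\cO)\bigr)^{[p]} .
\]
Now \eqref{roots} gives the statement for $h+1$.
\end{proof}

\begin{remark}
If $M$ is irreducible, then $f\in M_1$, and iterating Proposition~\ref{Cartier} gives the opposite inclusion for $\cO=\Fb(x)$.
So for all large $p$ and all $h\geq1$, level $h$ of the $p$-kernel spans the same $\Fb(x)$-space as the reduction of $F_{\sigma^h}$.
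Finitely many spaces of series in characteristic $0$ thus account for all large primes.
\end{remark}

\section{Lucas products}\label{Lucas}

\begin{theorem}\label{criterion}
Fix a model for $f$.
Let $p$ be a good prime, and let $\sigma\in\Gal(L/\Q)$ be the inverse of the Frobenius element at any place above $p$.
For each $h\geq1$, the series $f$ is $p^h$-Lucas if and only if $\sigma^h\in T$.
\end{theorem}

\begin{proof}
Let $q=p^h$ and $\tau=\sigma^h$.
Every prime divisor of the reduction of $X$ lies below a prime divisor of the reduction of $S$.
Therefore:
\begin{quote}
$(\ast)$ If $A\in\Fb(x)$ satisfies $\rho^nA\in\cO$ for the local ring $\cO$ of every prime divisor, then $A$ is a polynomial of degree at most $n$ in each variable.
\end{quote}

Suppose that $\tau\in T$.
By Proposition~\ref{Cartier} we have $\cF_{\sigma^j}(\cO)\subseteq\cF_{\sigma^{j+1}}(\cO)^{[p]}$ for all $j$.
So $\cF_1(\cO)$ lies in the $\cO$-span of the $q$th powers of elements of $\cF_\tau(\cO)$.
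By (C3) and (G1), we have $\cF_\tau(\cO)=\cF_1(\cO)=\cO\,af$ for some nonzero $a\in\rho^{-1}\cO$.
Hence $af\in\cO\,(af)^q$, and
\[
	f^{1-q}\in a^{q-1}\cO\subseteq\rho^{1-q}\cO .
\]
This holds for both kinds of $\cO$.
By $(\ast)$, the series $f^{1-q}\bmod p$ is a polynomial of degree at most $q-1$ in each variable, so $f$ is $q$-Lucas.

Conversely, suppose that $f$ is $q$-Lucas.
Then $\cK_h(\cO)=\cO f$, and Theorem~\ref{lower bound} gives
\begin{equation}\label{line}
	\cF_\tau(\cO)\subseteq\rho^{-1}\cO f\qquad\text{for every $\cO$.}
\end{equation}
We must lift this to characteristic $0$.
Let $g$ be a generator of $F_\tau$.
Choose, independently of $p$, a nonzero $J\in\Qb[x]$ and an integer $n\geq0$ such that $\rho^nJg$ is a section of $\cF_\tau$ on every chart.
By \eqref{line} and $(\ast)$, the reduction of $Jg/f$ is a polynomial of degree at most $n+1$ in each variable.
So the series
\begin{equation}\label{list}
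	Jg\qquad\text{and}\qquad x^\nu f\quad\bigl(\nu\in\{0,\dots,n+1\}^m\bigr)
\end{equation}
are linearly dependent modulo $\mathfrak p$.
By (G2) they are dependent over $\Qb$, which means that $g\in\Qb(x)f$.
Since $F_\tau\neq0$, we obtain $F_\tau=\Qb(x)f$.

Each generator of $\cF_\tau$ on a chart now has the form $af$ with $a\in K$.
By \eqref{line}, the reduction of $\rho a$ has no pole along any prime divisor of the chart, so it is regular.
By (G3), $\rho a$ is regular.
Thus $\tau\in T$.
\end{proof}

It remains to construct a model and to identify $T$.

\begin{proposition}\label{existence}
The data of Proposition~\ref{projective} extend to a model for $f$.
For this model, $T$ is nonempty if and only if conditions {\rm(i)} and {\rm(ii)} of Theorem~\ref{main} hold.
In that case $E\subseteq L$ and $T=\Gal(L/E)$.
\end{proposition}

\begin{proof}
Write $\gamma=\sum_Pc_P\gamma_P$, and let $L$ be a Galois number field containing the $c_P$.
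The required bases exist by (H2), and (C1) is part of Proposition~\ref{projective}.
The representation $V_\gamma$ is defined over $L$, and $V_{\tau\gamma}$ is its conjugate by $\tau$.
Hence $V_{\tau\gamma}$ is irreducible, and Lemma~\ref{Hodge line} applies to every $\tau\gamma$.
Part~(a) gives (C2).
Note that if $M$ is irreducible, then $M_1=M$, so $V_\gamma$ is the monodromy representation of $f$ and $E\subseteq L$.

Suppose that $\tau\in T$.
Then $f$ lies in the irreducible module $M_\tau$, so $M=M_\tau=M_1$.
By Lemma~\ref{Hodge line}(a), both $F_1$ and $F_\tau=\Qb(x)f$ are the last nonzero step of the Hodge filtration of $M$.
This proves (i).
By Lemma~\ref{Hodge line}(b),
\[
	\cF_1=\cF_\tau=\cO_S(\pi^*\Delta)\,f .
\]
This proves (C3).
It also shows that $\Delta\leq X_\infty$, which gives (ii).
Finally, $M_\tau=M_1$ implies $V_{\tau\gamma}\cong V_\gamma$, so $\tau$ fixes $E$.

Conversely, suppose that (i) and (ii) hold and that $\tau$ fixes $E$.
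Then $M_1=M$ and $F_1=\Qb(x)f$.
The irreducible representations $V_{\tau\gamma}$ and $V_\gamma$ have the same character, so they are isomorphic.
An isomorphism commutes with $N$.
It therefore maps $\tau\gamma\in\Gamma_\CC\cap V_{\tau\gamma}=N^wV_{\tau\gamma}$ into $N^wV_\gamma$, which is $\CC\gamma$ by Lemma~\ref{Hodge line}(b).
By semisimplicity, some endomorphism of $V_\CC$ maps $\tau\gamma$ to $\gamma$.
By (H1) we get $M_1\subseteq M_\tau$, and so $M_\tau=M$.
Lemma~\ref{Hodge line} now gives $F_\tau=\Qb(x)f$ and $\cF_\tau=\cO_S(\pi^*\Delta)f$.
The coefficient of $X_0$ in $\Delta$ is at most $0$, because $f(0)=1$.
Together with (ii), this gives $\Delta\leq X_\infty$.
Thus $\tau\in T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Apply Theorem~\ref{criterion} to the model of Proposition~\ref{existence}.
If (i) or (ii) fails, then $T$ is empty, and $f$ is not $q$-Lucas for any power $q$ of a good prime.

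Otherwise $T=\Gal(L/E)$.
Whether $f$ is $p$-Lucas does not depend on the choice of a place above $p$.
So the conjugacy class of $\sigma$ lies either inside $T$ or outside $T$.
By Chebotarev's theorem every conjugacy class arises from a good prime, and hence $T$ is normal.
Thus $E$ is Galois over $\Q$, and $\sigma^h\in T$ if and only if the residue degree of $p$ in $E$ divides $h$.
\end{proof}

\section{Computing the Lucas primes}\label{computing}

Hodge theory was needed to show that a model exists, but the definition of a model is purely algebraic, and Theorem~\ref{criterion} holds for every model.
So we may simply search for one.

\begin{lemma}\label{zero test}
Given finitely many $K$-linear combinations of derivatives of $f$ and of series $\gamma_P(\eta)$, one can compute all the linear relations among them over $\Qb$.
\end{lemma}

\begin{proof}
Such a combination $g$ is a Laurent series in $t$ whose coefficients are computable algebraic functions of $y$.
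It is built from diagonals of algebraic series by differentiation, addition, and multiplication by algebraic functions.
By Lipshitz's theorem~\cite{Lipshitz} and the usual closure properties of D-finite series, whose proofs are constructive, we can compute a nonzero linear differential operator in $t$, with coefficients in $\Qb(t,y)$, that annihilates $g$.
If $g\neq0$, then its order in $t$ is an integer root of the indicial polynomial at $t=0$.
So finitely many coefficients decide whether $g=0$.

To find all relations, compute the relations among longer and longer truncations, and stop when a basis of them passes this test.
\end{proof}

\begin{algorithm}[ht]
\SetArgSty{}
\DontPrintSemicolon
\KwIn{$(R,Q,B)$ such that $Q(0)\neq0$ and $f=\mathcal D_B(R/Q)$ has constant term $1$}
Enumerate finite algebraic data over $\Qb$ until a model for $f$ is found\;
Compute $T\subseteq\Gal(L/\Q)$\;
Compute $p_0$ such that every prime $p>p_0$ is good\;
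\For{each prime $p\leq p_0$ with $p\nmid Q(0)$}{
	Use an automaton for $a_n\bmod p$ to decide whether $f$ is $p$-Lucas\;
}
\Return $L$, $T$, $p_0$, and the Lucas primes found\;
\caption{Computing the Lucas primes of a diagonal.}\label{Lucas algorithm}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{algorithm theorem}]
We show that each step of Algorithm~\ref{Lucas algorithm} can be carried out.

We enumerate the data of Definition~\ref{model} together with identities, as in the proof of Theorem~\ref{lower bound}, that witness (C1) and (C2).
The conditions on the given varieties, morphisms, and coordinates are first-order statements about the coefficients of their equations, so they can be decided by quantifier elimination.
Whether given cocycles form bases of coherent cohomology modules is decided by a Gr\"obner basis computation.
The identities and the conditions $F_\tau\neq0$ are tested with Lemma~\ref{zero test}.

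If $\tau\in T$, then $(\ast)$, applied in characteristic $0$, shows that the list \eqref{list} is linearly dependent for each generator $g$ of $F_\tau$.
We test this with Lemma~\ref{zero test}.
If it holds, we obtain the generators of $\cF_\tau$ explicitly in the form $af$ with $a\in K$, and $\tau\in T$ if and only if all the functions $\rho a$ are regular.
This computes $T$, and it reduces (C3) to a comparison of fractional ideals.
By Proposition~\ref{existence}, the search ends.

Next we find $p_0$.
Quantifier elimination is valid in all characteristics at once, so it produces a finite set of primes outside which a given first-order condition survives reduction.
This covers (G3) as well.
A Gr\"obner basis computation survives reduction at every place where all the nonzero numbers that it encounters are units.
Condition (G1) is read off from the identities, (G2) from a nonzero minor of a matrix of coefficients, and (G4) from the degrees in B\'ezout's theorem.

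For a prime $p\nmid Q(0)$, the method of~\cite[Theorem~5.1]{RY} computes an automaton for $a_n\bmod p$.
The product of the values $a_r \bmod p$ over the digits $r$ of $n$ is also computed by an automaton, and equality of two automatic sequences is decidable.

By Theorem~\ref{criterion}, a prime $p>p_0$ is a Lucas prime if and only if $\sigma\in T$.
If $T$ is empty, there are none.
Otherwise there are infinitely many, and Theorem~\ref{main} and Chebotarev's theorem show that $T$ is a normal subgroup with fixed field $E$.
\end{proof}

\begin{remark}
We have no useful bound on the running time of Algorithm~\ref{Lucas algorithm}.
It also gives no information at the finitely many primes dividing $Q(0)$, where the coefficients of $f$ need not be integral.
\end{remark}

\section{Consequences and examples}\label{examples}

\begin{corollary}
Let $f$ be a diagonal with infinitely many Lucas primes.
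\begin{enumerate}
\item[\rm(a)]
The monodromy representation of $f$ is irreducible.
The Lucas primes have density $1/h$ for an integer $h\geq1$, and $f$ is $p^h$-Lucas for all large $p$.
\item[\rm(b)]
If the density exceeds $1/2$, then all but finitely many primes are Lucas primes, and in a suitable basis the monodromy matrices have integer entries.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (a) is Theorem~\ref{main} with $h=[E:\Q]$.
In (b) we must have $E=\Q$.
The monodromy then spans a central simple $\Q$-algebra whose complexification is $\operatorname{End}V_\gamma$.
This algebra contains $N^w$, which has rank $1$ by Lemma~\ref{Hodge line}(b), so it is a matrix algebra over $\Q$.
The ring generated by the monodromy is a finitely generated $\Z$-module, since the monodromy preserves the integral homology of $Y_x$.
It therefore preserves a lattice.
\end{proof}

\begin{example}
Let $f$ be algebraic.
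Its monodromy is finite, so its Hodge filtration has a single step, and (i) says that $\dim M=1$.
Equivalently, $f=J^{-1/s}$ for a rational function $J$; take $s$ minimal.
Condition (ii) says that $J$ is a polynomial of degree at most $s$ in each variable.
The trace field is the $s$th cyclotomic field, so the large Lucas primes are those with $p\equiv1 \bmod s$.
This recovers the classification of algebraic Lucas series~\cite{AGS,ABD}.
\end{example}

\begin{example}
Let $a_n=(\frac15)_n(\frac45)_n/n!^2$, whose generating function is the diagonal of $\bigl((1-z_1)(1-z_2)^4\bigr)^{-1/5}$.
By~\cite[Theorem~5.2]{RY}, every $p\equiv1 \bmod 5$ is a Lucas prime.
Theorem~\ref{main} turns this partial information into the answer for all large primes.
The monodromy lies in $\mathrm{SL}_2(\CC)$ and has traces $2$, $2$, and $2\cos\frac{2\pi}5$ at $0$, $1$, and $\infty$, so $E=\Q(\sqrt5)$.
Hence a large prime $p$ is a Lucas prime if and only if $p\equiv\pm1 \bmod 5$, and the series is $p^2$-Lucas for the other large primes.
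\end{example}

The last example shows that the dichotomy of Theorem~\ref{main} fails for a slightly more general kind of congruence.

\begin{example}
Let $g_n=\binom{2n}n^2$ and $s_n=g_0+\dots+g_n$.
Both generating functions are diagonals.
The Lucas congruences for $g_n$ give
\[
	s_{pn+r}\equiv g_n\,s_r+s_{n-1}\,s_{p-1}\mod p
	\qquad(n\geq1,\ 0\leq r<p).
\]
So the congruence $s_{pn+r}\equiv g_ns_r \bmod p$ holds for all $n$ and $r$ if and only if $p\mid s_{p-1}$.
For $p>5$,
\[
	s_{p-1}\equiv\sum_j\binom{(p-1)/2}j^216^j \mod p
\]
is, up to sign, the Hasse invariant of the elliptic curve $y^2=x(x-1)(x-16)$.
This curve has $j$-invariant $241^3/225$, so it has no complex multiplication.
Its supersingular primes form an infinite set~\cite{Elkies} of density $0$~\cite{Serre}, and no splitting law describes such a set.
\end{example}

\begin{question}
Let $f$ be a D-finite series with integer coefficients and positive radius of convergence.
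Are its Lucas primes either finite in number or, up to a finite set, the primes that split completely in a number field?
\end{question}

By Theorem~\ref{main}, a negative answer in one variable would disprove Christol's conjecture~\cite{Christol} that every such series is a diagonal.

\end{document}
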